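\documentclass[10pt]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,mathrsfs,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\sS}{\mathscr S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\sfb}{\mathsf b}
\newcommand{\sfd}{\mathsf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\xs}{\xi_\star}
\newcommand{\trel}{t_{\mathrm{rel}}}
\newcommand{\Econn}{E_{\mathrm{conn}}}
\renewcommand{\d}{\,\mathrm d}
\renewcommand{\subset}{\subseteq}
\renewcommand{\supset}{\supseteq}
\DeclareMathOperator{\Var}{Var}

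\title{Relaxation time of sparse multi-species spin glasses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the exponential growth rate of the relaxation time of the Metropolis dynamics, at every temperature, for pure and strongly balanced multi-species spin glasses with sparse $\{0,1\}$-valued spins. The covariance need not be convex, and the largest average submatrix and subtensor problems are covered. For mixed models, we find the exact energy barrier between near ground states. At low temperature, these barriers are strictly higher than the bounds obtained by fixing an overlap.
\end{abstract}

\maketitle

\section{Introduction}

The limit free energy of mean-field spin glasses is now known without convexity assumptions \cite{CIM,CM,BCHIM}. Far less is known about the barriers between the states of these systems, and hence about the time a local dynamics needs to reach equilibrium. We compute both in the regime of sparse spins.

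We begin with the model. Let $\sS$ be a finite set of species, and let $\lambda=(\lambda_s)_{s\in\sS}$ be a probability vector with positive entries. For each $n$, let $V$ be the disjoint union of sets $(V_s)_{s\in\sS}$ of cardinality $n$, and write $s(a)$ for the species of $a\in V$. Let $k=k(n)$ be such that every $\lambda_sk$ is an integer, with
\[
k\to\infty,\qquad k/n\to0,\qquad\text{and set}\qquad N:=k\log(n/k).
\]
For $B\subset V$, we write $\|B\|:=|B|/k$ and $R(B):=(|B\cap V_s|/k)_{s\in\sS}$. The configuration space is $\Sigma:=\{A\subset V:R(A)=\lambda\}$, and $\log|\Sigma|=(1+o(1))N$. We fix a polynomial
\[
\xi(w)=\sum_{p=2}^{p_{\max}}\ \sum_{s_1,\dots,s_p\in\sS}\gamma_{s_1,\dots,s_p}^2\,w_{s_1}\cdots w_{s_p}\qquad\text{with }\xi(\lambda)=1,
\]
where the coefficients $\gamma$ are nonnegative. Given independent standard Gaussians $(g_{a_1,\dots,a_p})$, we set, for every $B\subset V$,
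\[
H(B):=\sqrt N\sum_{p=2}^{p_{\max}}k^{-p/2}\sum_{a_1,\dots,a_p\in B}\gamma_{s(a_1),\dots,s(a_p)}\,g_{a_1,\dots,a_p},\qquad h(B):=\frac{H(B)}N .
\]
Thus $\E H(B)H(B')=N\xi(R(B\cap B'))$. Let $\xs(t):=\xi(t\lambda)$. Throughout the paper, we assume that the model is \emph{strongly balanced}, meaning that
\begin{equation}\label{e.balanced}
\xi(w)\le\xs\Big(\sum_{s\in\sS}w_s\Big)\qquad\text{for every }w\in\prod_{s\in\sS}[0,\lambda_s].
\end{equation}
This strengthens the balance condition of \cite{BatesSohn} and \cite[Section~7]{CM}. It holds for every one-species model. By the arithmetic-geometric mean inequality, it also holds for the non-convex monomials $\prod_s(w_s/\lambda_s)^{p\lambda_s}$ with integer exponents, and for their mixtures. The model is \emph{pure} if $\xi$ is homogeneous, in which case $\xs(t)=t^p$. With $p$ species of equal sizes and $\xi(w)=p^pw_1\cdots w_p$, the energy is proportional to the average of a subtensor of a Gaussian tensor.

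Fix $\beta>0$, and let $\pi$ be the probability measure on $\Sigma$ proportional to $e^{\beta H}$. We write $A\sim A'$ if $A,A'\in\Sigma$ differ by the replacement of one element. The Metropolis dynamics proposes such replacements at random. Its Dirichlet form and its relaxation time are
\[
\cE(\varphi):=\frac1{2kn}\sum_{A\sim A'}\min\{\pi(A),\pi(A')\}\big(\varphi(A)-\varphi(A')\big)^2,\qquad \trel:=\sup_{\varphi\text{ nonconstant}}\frac{\Var_\pi\varphi}{\cE(\varphi)} .
\]
For $v\ge0$, let
\begin{equation}\label{e.f}
f_\beta(v):=\max_{0\le u\le1}\big\{\beta u\sqrt{2v}+1-u^2\big\}=\inf_{0<m\le1}\Big\{\frac1m+\frac{m\beta^2v}2\Big\}.
\end{equation}
This equals $1+\beta^2v/2$ if $\beta^2v\le2$, and $\beta\sqrt{2v}$ otherwise. We define
\begin{equation}\label{e.b}
\Phi(q):=\int_q^1f_\beta(\xs'(t))\d t,\qquad \sfb(\beta):=\max_{0\le q\le1}\big\{\beta\sqrt2\,(1-\xs(q))-\Phi(q)\big\}.
\end{equation}
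Our main result is the following.

\begin{theorem}\label{t.main}
If the model is pure, then for every $\beta>0$,
\[
\lim_{n\to\infty}\frac1N\log\trel=\sfb(\beta)\qquad\text{in probability}.
\]
\end{theorem}

The continuous-time mixing time has the same exponent, since $\log(1/\min\pi)=O(N)$ with high probability. So does every reversible dynamics whose rates are within a factor $e^{o(N)}$ of the Metropolis rates. One checks from \eqref{e.b} that $\sfb(\beta)>0$ exactly when $\beta>\sqrt2(1-\sqrt{1-1/p})$.

Our second result covers mixed models. The maximum of $h$ over $\Sigma$ converges to $\sqrt2$. Let $q_*\in(0,1)$ be the solution of $\xs'(q_*)=1$, and set
\[
\Econn:=\sqrt2\,\xs(q_*)+\int_{q_*}^1\sqrt{2\xs'(t)}\d t .
\]
For $y,y'\in\Sigma$, let $\mathsf L(y,y')$ be the largest $E$ for which there is a path $y=A_0\sim A_1\sim\dots\sim A_T=y'$, of any length, along which $h\ge E$.

\begin{theorem}\label{t.barrier}
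For every $\eps>0$, there is $\eta>0$ such that the following holds with probability tending to one. For all $y,y'\in\Sigma$ with $h(y),h(y')\ge\sqrt2-\eta$ and $\|y\cap y'\|\le\frac12$,
\[
|\mathsf L(y,y')-\Econn|\le\eps .
\]
Moreover, for every $\beta>0$, we have $\trel\ge e^{N(\sfb(\beta)-\eps)}$ with probability tending to one.
\end{theorem}

For $\beta\ge\sqrt2$, the maximum in \eqref{e.b} is attained at $q_*$, and $\sfb(\beta)=\beta(\sqrt2-\Econn)$. For pure models, the Arrhenius law is therefore exact throughout the low-temperature phase. For the largest average submatrix problem ($p=2$), we find $\Econn=\frac43-\frac{\sqrt2}{12}$ and, with $\kappa=\beta\sqrt2-\beta^2/2$,
\[
\sfb(\beta)=\begin{cases}
0&\text{if }\beta\le\sqrt2-1,\\[2pt]
\dfrac{(2\kappa-1)^2}{4\kappa}+\dfrac{(\beta-1)_+^3(3\beta+1)}{6\beta^2}&\text{if }\sqrt2-1\le\beta\le\sqrt2,\\[8pt]
\beta\big(\tfrac{13\sqrt2}{12}-\tfrac43\big)&\text{if }\beta\ge\sqrt2 .
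\end{cases}
\]

The exponent of the relaxation time is known for the random energy model, where the energies are independent \cite{FIKP}. Bounds for its hierarchical version are in \cite{NF}, and a quadratic model with boundedly many basins is treated in \cite{GGY}. For Ising and spherical spin glasses, exponentially slow mixing has been proved in many regimes \cite{BJ,GJ,Sellke,KW,Badiei}, without matching constants; see \cite{RBC,Rizzo} for the physics of these barriers. To our knowledge, the exponent had not been determined for a glassy $p$-spin landscape with fixed $p$.

The equilibrium properties of the sparse model are studied in \cite{BDN,EKPZ,EKuPZ,HK}. A greedy algorithm reaches the energy $\int_0^1\sqrt{2\xs'}$, equal to $4/3$ for matrices \cite{GL}, and this is optimal among online algorithms \cite{BGG}. Since $\Econn<\int_0^1\sqrt{2\xs'}$, distinct near ground states connect only strictly below this algorithmic threshold. The quantity $\Phi(q)$ is the free energy of a layer-by-layer completion of a set of size $qk$. Such formulas first appeared for the continuous random energy model \cite{AM,Ho}.

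The usual way to bound $\trel$ from below is to cut the configuration space along a level set of an overlap \cite{FP,BJ,BWZ}. A first-moment estimate of the cut $\{A:\|A\cap y\|=q\}$ around a ground state $y$ gives \eqref{e.b} with $\Phi(q)$ replaced by $(1-q)f_\beta\big(\frac{1-\xs(q)}{1-q}\big)$. By Jensen's inequality, this is strictly smaller than $\sfb(\beta)$ for pure models with $\beta>\sqrt{2/p}$. The missing information is that a path cannot jump to the best configurations on the cut. It has to build them, and it may take exponentially many steps to do so.

Our lower bound handles all such paths at once. We attach to every set $B$ an exponent $S(B)$, roughly the logarithm of the number of sets that look like $B$. This function is approximately submodular. We show that every path from one near ground state to another visits a configuration $A$ that can be assembled, a few elements at a time, through sets on which $S$ does not exceed $S(A)$. This property yields the sharp bound on the energy of $A$. The function $S$ and the closures we use are modelled on the predimensions of \cite{Hrushovski} and the extension counts of \cite{Spencer}. The uncrossing step is inspired by monotonicity theorems in graph searching \cite{BienstockSeymour}. For the upper bound, we use a flow of random paths \cite{Sinclair}. Each path erases its starting configuration block by block, and keeps rebuilding a layer-by-layer completion of what remains.

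Our results have two limitations. For mixed models we prove only the lower bound on $\trel$. We also do not settle the problem for the dense Ising and spherical models of \cite{CIM,CM}. The proof uses that the entropy of a sparse set is proportional to its size, and we know of no substitute for this on the cube or on the sphere.

\medskip
\noindent\textbf{Organization of the paper.} Section~\ref{s.cost} introduces the cost of a set and describes near ground states. Section~\ref{s.lower} constructs the separating set behind the lower bounds. Section~\ref{s.upper} constructs the random paths and estimates their congestion. Section~\ref{s.conclusion} proves Theorems~\ref{t.main} and~\ref{t.barrier}.

\section{Cost of a set and near ground states}\label{s.cost}

This section collects the first- and second-moment estimates. We write ``whp'' for ``with probability tending to one''. Constants $C$ depend only on $\xi$, $\lambda$ and $\beta$. The notations $O(k)$ and $o(N)$ may also depend on the other fixed parameters. We set $\ell:=\log(n/k)$, so that $k=N/\ell=o(N)$. Since $\binom{|V|}j\le(e|V|/j)^j$,
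\begin{equation}\label{e.count}
\text{the number of subsets of $V$ of cardinality $j$ is at most }e^{j\ell+Ck}.
\end{equation}

Let $\cT(B)$ be the set of tuples of length between $2$ and $p_{\max}$ with entries in $B$. A tuple $e=(a_1,\dots,a_p)$ has mass $\nu(e):=k^{-p}\gamma^2_{s(a_1),\dots,s(a_p)}$. For a set $D$ of tuples, let
\[
W(D):=N^{-1/2}\sum_{e\in D}\nu(e)^{1/2}g_e .
\]
Then $h(B)=W(\cT(B))$, and we write $\xi(B):=\nu(\cT(B))=\xi(R(B))$. If $B$ is contained in a configuration, then \eqref{e.balanced} gives $\xi(B)\le\xs(\|B\|)\le\|B\|^2$.

Let $Y\subset V$, and let $\cP$ be a family of disjoint subsets of $V$. Its \emph{cells} are the sets $(P_1\times\dots\times P_p)\setminus\cT(Y)$ with $P_1,\dots,P_p\in\cP$. We define
\[
c(\cP\,|\,Y):=\sum_{\text{cells }D}\frac{W(D)^2}{2\nu(D)},\qquad c_r(B\,|\,Y):=\max_{\cP}c(\cP\,|\,Y).
\]
The maximum is over families of at most $r$ disjoint subsets of $B$, and $0/0:=0$. We omit $Y$ when it is empty. The \emph{cost} $c_r(B\,|\,Y)$ is nondecreasing in $B$ and in $r$. By the Cauchy--Schwarz inequality, splitting a cell can only increase the sum. We will often use that
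\begin{equation}\label{e.young}
\frac{W(D)^2}{2\nu(D)}\ge tW(D)-\frac{t^2}2\nu(D)\qquad\text{for every }t\in\R.
\end{equation}
The variable $2Nc(\cP\,|\,Y)$ is chi-squared with at most $p_{\max}r^{p_{\max}}$ degrees of freedom, and there are at most $(r+1)^{|B|}$ families in $B$.

\begin{lemma}[First moment]\label{l.first}
Fix $r\ge1$ and $\eta\in(0,1)$. Whp, for every $\sigma\in\R$, the number of sets $B\subset V$ with $(1+\eta)\|B\|-c_r(B)\le\sigma$ is at most $e^{N(\sigma+\eta)}$. In particular, $c_r(B)\le(1+\eta)\|B\|+\eta$ for every $B$.
\end{lemma}

\begin{proof}
Fix $t\in(\frac1{1+\eta},1)$. By \eqref{e.count}, and since $\ell\to\infty$,
\[
\E\sum_Be^{-tN((1+\eta)\|B\|-c_r(B))}\le(1-t)^{-p_{\max}r^{p_{\max}}}\sum_{j\ge0}e^{j\ell+Ck}(r+1)^je^{-t(1+\eta)j\ell}=e^{O(k)} .
\]
So the sum is whp at most $e^{\eta N/2}$, and the number of sets in question is at most $e^{N(t\sigma+\eta/2)}$. Since $t>\frac12$, this is less than $1$ if $\sigma<-\eta$, and at most $e^{N(\sigma+\eta)}$ otherwise.
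\end{proof}

\begin{lemma}[Continuity]\label{l.continuity}
Fix $\delta>0$. Whp, $|h(B)-h(B')|\le C\sqrt\delta$ for all $B,B'$ with $\|B\|,\|B'\|\le1$ and $\|B\triangle B'\|\le\delta$.
\end{lemma}

\begin{proof}
The difference is a centered Gaussian of variance at most $C\delta/N$, and there are at most $e^{3N}$ pairs.
\end{proof}

\begin{lemma}[Near ground states]\label{l.ground}
Fix $\eta\in(0,1)$, and let $\Sigma_\eta:=\{y\in\Sigma:h(y)\ge\sqrt2-\eta\}$. Whp, the following holds.
\begin{enumerate}
\item The set $\Sigma_\eta$ contains two disjoint configurations.
\item If $y\in\Sigma_\eta$ and $B\subset y$, then $|h(B)-\sqrt2\,\xi(B)|\le C\sqrt\eta$.
\item If $y,y'\in\Sigma_\eta$ and $\|y\cap y'\|\le\frac12$, then $\|y\cap y'\|\le C\sqrt\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Keep half of each $V_s$, and let $X$ count the configurations in these halves with $h\ge\sqrt2$. Then $\E X=e^{o(N)}$. There are at most $e^{(2-q)N+O(k)}$ pairs with overlap $\|A\cap A'\|=q$. Each contributes at most $e^{-2N/(1+q^2)}\le e^{-(2-q)N}$ to $\E X^2$. Hence $\P(X\ge1)\ge e^{-o(N)}$. By Gaussian concentration of the maximum of $h$, whp one of these configurations lies in $\Sigma_\eta$. The same applies to the other halves.

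(2) With $D_1:=\cT(B)$ and $D_2:=\cT(y)\setminus\cT(B)$, Lemma~\ref{l.first} gives
\[
\sum_{i=1}^2\frac{(W(D_i)-\sqrt2\,\nu(D_i))^2}{2\nu(D_i)}\le c_2(y)-\sqrt2\,h(y)+1\le4\eta .
\]

(3) Let $q:=\|y\cap y'\|$ and $D:=\cT(y)\cup\cT(y')$. By Lemma~\ref{l.first}, \eqref{e.young} and part (2),
\[
2-q+3\eta\ge c_3(y\cup y')\ge\sqrt2\,W(D)-\nu(D)\ge2-\xi(y\cap y')-C\sqrt\eta .
\]
Thus $q-q^2\le C\sqrt\eta$.
\end{proof}

\section{Uncrossing and the lower bound}\label{s.lower}

Set
\[
F(q):=\beta\sqrt2\,\xs(q)+\Phi(q),\qquad F_*:=\min_{[0,1]}F=\beta\sqrt2-\sfb(\beta).
\]
Since $f_\beta(v)\ge\beta\sqrt{2v}\ge\beta\sqrt2\,v$ for $v\le1$, the function $F$ is nonincreasing on $[0,q_*]$. For $\cO\subset\Sigma$, let $\partial\cO$ be the set of configurations outside $\cO$ that have a neighbor in $\cO$. The goal of this section is the following result.

\begin{proposition}[Separating set]\label{p.cut}
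For every sufficiently small $\eps>0$, there is $\eta_0\in(0,\eps)$ such that the following holds whp. For all $y,y'\in\Sigma_{\eta_0}$ with $\|y\cap y'\|\le\frac12$, there is $\cO\subset\Sigma$ with $y'\in\cO$, $y\notin\cO$, and
\[
\sum_{A\in\partial\cO}e^{\beta H(A)}\le e^{N(F_*+C\eps)} .
\]
\end{proposition}

We first define the function $S$. We then bound the energy of a configuration that can be assembled without overshooting its own value of $S$. Finally, we construct $\cO$ so that every point of $\partial\cO$ is of this kind.

\subsection{An approximately submodular function}

Let
\[
\bar m:=\min\{1,\sqrt2/\beta\},\qquad\kappa:=\bar m\beta\sqrt2-\frac{\bar m^2\beta^2}2\in(0,1],\qquad\theta:=\max_{0\le q\le1}\{q-(\kappa-\eps)\xs(q)\},
\]
where $\eps<\kappa$. We choose the remaining parameters as
\[
\delta:=\frac{\eps\,\xs(q_*)}{10},\qquad L:=\frac{10}{\delta^2},\qquad j_*:=\frac{2L}\delta+2,\qquad\mu:=\frac\delta{j_*},\qquad\eta:=\frac{\delta\mu}4 .
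\]
Since $q-\xs(q)$ is maximal at $q_*$,
\begin{equation}\label{e.theta}
\theta\ge\max_q\{q-\xs(q)\}+10\delta .
\end{equation}
Take $\eta_0\le\eta/8$ so small that the errors in parts (2) and (3) of Lemma~\ref{l.ground}, applied with $\eta_0$, are at most $\eta$. Let $r_1:=1$ and $r_{i+1}:=(r_i+1)^2$, and let $M$ be a large integer. For $y\in\Sigma_{\eta_0}$, we set
\[
\bar c(B):=\frac1M\sum_{i=1}^Mc_{r_i}(B\,|\,y),\qquad S(B):=(1+\delta)\|B\|-\bar c(B)-(\kappa-\eps)\,\xi(B\cap y).
\]
The function $\bar c$ is nondecreasing and vanishes on subsets of $y$. Averaging over $i$ makes it approximately supermodular.

\begin{lemma}\label{l.S}
If $M$ is large enough in terms of $\eps$, then whp, for every $y\in\Sigma_{\eta_0}$, the following holds.
\begin{enumerate}
\item If $\|X\|,\|X'\|\le L^2$, then $S(X\cup X')+S(X\cap X')\le S(X)+S(X')+\eta$.
\item If $B\subset B'$, $\|B'\|\le1$ and $D:=\cT(B')\setminus(\cT(B)\cup\cT(y))$, then
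\[
\bar c(B')-\bar c(B)\ge\frac{W(D)^2}{2\nu(D)}-\eta .
\]
\item Every $Y\supset y$ satisfies $S(Y)-S(y)\ge\frac\delta2\|Y\setminus y\|-\eta$. For every $\sigma$, at most $e^{N(\sigma+\eta)}$ of these sets satisfy $S(Y)-S(y)\le\sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Y\supset y$. Splitting each set of a family according to $y$, and adding the rest of $y$ as one more set, we obtain
\begin{equation}\label{e.split}
c_r(Y\,|\,y)+\tfrac12h(y)^2\le c_{2r+1}(Y).
\end{equation}
With Lemma~\ref{l.first}, this gives $c_{r_{M+1}}(B\,|\,y)\le2\|B\|+3$ for every $B$. Hence replacing each $r_i$ by $r_{i+1}$ in the definition of $\bar c(B)$ increases it by at most $(2\|B\|+3)/M$.

For (1), take optimal families in $X$ and $X'$, with unions $U$ and $U'$. They generate a partition of $U\cup U'$ into at most $r_{i+1}$ sets, which refines both families. A cell of this partition lying in $\cT(U)$ or $\cT(U')$ lies in $\cT(U\cup U')$. A cell lying in both lies in $\cT(U\cap U')$. Therefore
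\[
c_{r_i}(X\,|\,y)+c_{r_i}(X'\,|\,y)\le c_{r_{i+1}}(X\cup X'\,|\,y)+c_{r_{i+1}}(X\cap X'\,|\,y).
\]
We average over $i$. The function $\xi(\cdot\cap y)$ is supermodular for the same reason, and $\|\cdot\|$ is modular.

For (2), complete an optimal family in $B$ with the rest of $B$ and with $B'\setminus B$. The cells involving $B'\setminus B$ partition $D$. Thus $c_{r_{i+1}}(B'\,|\,y)\ge c_{r_i}(B\,|\,y)+W(D)^2/(2\nu(D))$, and we average over $i$.

For (3), let $r:=2r_M+1$. By \eqref{e.split} and $h(y)^2/2\ge1-\eta/4$,
\[
S(Y)-S(y)=(1+\delta)\|Y\setminus y\|-\bar c(Y)\ge\Big[\big(1+\tfrac\eta4\big)\|Y\|-c_r(Y)\Big]+\frac\delta2\|Y\setminus y\|-\frac\eta2 .
\]
Both claims follow from Lemma~\ref{l.first}, applied with $\eta/4$.
\end{proof}

The rest of the section is deterministic, on the events of Lemmas~\ref{l.ground} and~\ref{l.S}. We define
\[
\sfd(X):=\min_{Y\supset X\cup y}S(Y)-S(y),\qquad J(X):=S(X)-(1-\delta)\,\sfd(X).
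\]
The function $\sfd$ is nondecreasing, and
\begin{equation}\label{e.d}
\frac\delta2\|X\setminus y\|-\eta\le\sfd(X)\le(1+\delta)\|X\setminus y\|-\bar c(X)=S(X)-S(X\cap y).
\end{equation}
Consequently, with $q:=\|X\cap y\|$,
\begin{equation}\label{e.J}
J(X)\ge S(X\cap y)+\delta\,\sfd(X),\qquad S(X\cap y)\ge q-(\kappa-\eps)\xs(q)\ge0 .
\end{equation}
In particular, $J(X)\le1$ implies $\|X\|\le L$.

The function $\sfd$ also controls the number of configurations. If $A\in\Sigma$ and $\sfd(A)\le\sigma\le2$, then $A$ is a subset of one of at most $e^{N(\sigma+\eta)}$ sets $Y$, each with $\|Y\|\le L$. Since $-\eta\le\sfd\le1+\delta$ on $\Sigma$, discretizing $\sigma$ gives, for large $n$,
\begin{equation}\label{e.kraft}
\sum_{A\in\Sigma}e^{-N\sfd(A)}\le e^{3\eta N}.
\end{equation}

\subsection{Chains without overshoot}

A \emph{chain} is a sequence $\emptyset=X_0\subset X_1\subset\dots\subset X_j$ with $\|X_i\setminus X_{i-1}\|\le\delta$ for every $i$.

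\begin{lemma}[Energy bound]\label{l.energy}
Let $(B_i)_{i\le j}$ be a chain with $j\le j_*$ and $B_j=A\in\Sigma$. If $S(B_i)\le S(A)+2\delta$ for every $i$, then
\[
\beta h(A)\le F_*+\frac{\theta-S(A)}{\bar m}+C\eps .
\]
\end{lemma}

\begin{proof}
Let $m(t)$ be the minimizer of $\frac1m+\frac{m\beta^2}2\xs'(t)$ over $m\in(0,\bar m]$. This function is nonincreasing and bounded below by $1/C$. Set $t_i:=\|B_i\|$ and $m_i:=m(t_i)$, so that $m_0=\bar m$.

\smallskip\noindent\emph{Step 1: One increment.}
Split $\cT(B_i)\setminus\cT(B_{i-1})$ into its part $D_i'$ inside $\cT(y)$ and the remainder $D_i$. By \eqref{e.young} and Lemma~\ref{l.S}(2),
\[
\beta W(D_i)\le\frac{m_i\beta^2}2\nu(D_i)+\frac{\bar c(B_i)-\bar c(B_{i-1})+\eta}{m_i}.
\]
The function $m\mapsto m\beta\sqrt2-m^2\beta^2/2$ increases on $(0,\bar m]$. So Lemma~\ref{l.ground}(2) gives
\[
\beta W(D_i')\le\beta\sqrt2\,\nu(D_i')+2\beta\eta\le\Big(\frac{m_i\beta^2}2+\frac\kappa{m_i}\Big)\nu(D_i')+2\beta\eta .
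\]
We add these bounds, sum over $i$, and use $j_*\eta\le\delta\le\eps$ to find
\begin{equation}\label{e.three}
\beta h(A)\le\frac{\beta^2}2\sum_im_i\big(\xi(B_i)-\xi(B_{i-1})\big)+\sum_i\frac{t_i-t_{i-1}}{m_i}-\sum_i\frac{S(B_i)-S(B_{i-1})}{m_i}+C\eps .
\end{equation}

\smallskip\noindent\emph{Step 2: Summation by parts.}
We have $\xi(B_i)\le\xs(t_i)$, with equality at both ends. Since $m_i$ is nonincreasing, the first sum in \eqref{e.three} is at most $\sum_im_i(\xs(t_i)-\xs(t_{i-1}))\le\int_0^1m\,\xs'$. The second sum is at most $\int_0^1m^{-1}+C\delta$. The third sum equals
\[
\frac{S(A)}{\bar m}+\sum_{i\ge1}\Big(\frac1{m_i}-\frac1{m_{i-1}}\Big)\big(S(A)-S(B_{i-1})\big)\ge\frac{S(A)}{\bar m}-C\delta .
\]
Thus $\beta h(A)\le I-S(A)/\bar m+C\eps$, where $I:=\int_0^1\big(\frac1m+\frac{m\beta^2}2\xs'\big)$.

\smallskip\noindent\emph{Step 3: Evaluation.}
Let $q\in[q_*,1]$ minimize $F$. For $t\ge q_*$, the number $m(t)$ is also the minimizer over $(0,1]$, so the integrand of $I$ equals $f_\beta(\xs'(t))$ by \eqref{e.f}. On $[0,q]$, we bound the integrand by its value for $m=\bar m$. This gives
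\[
I\le\frac q{\bar m}+\frac{\bar m\beta^2}2\xs(q)+\Phi(q)=F(q)+\frac{q-\kappa\xs(q)}{\bar m}\le F_*+\frac\theta{\bar m}.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{p.cut}}

Let $\tau:=\theta-2\delta$. We call a chain \emph{admissible} if $J\le\tau$ on each of its terms. Let $\cO$ be the set of $A\in\Sigma$ that are contained in the last term of some admissible chain.

\smallskip\noindent\emph{Step 1: $y\notin\cO$ and $y'\in\cO$.}
Let $q$ attain the maximum defining $\theta$. A chain whose last term contains $y$ has a term $X$ with $\|X\cap y\|\in[q-\delta,q]$. By \eqref{e.J}, $J(X)\ge\theta-\delta-\eta>\tau$. Hence $y\notin\cO$.

Now take a chain ending at $y'$ whose terms $B$ satisfy $R(B)=\|B\|\lambda+O(1/k)$. For such a term, let $D:=\cT(B)\setminus\cT(y)$. By \eqref{e.young} and Lemma~\ref{l.ground},
\[
\bar c(B)\ge\sqrt2\,W(D)-\nu(D)\ge\nu(D)-3\eta\ge\xi(B)-4\eta .
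\]
So $J(B)\le S(B)+\eta\le\|B\|-\xs(\|B\|)+2\delta$, which is at most $\tau$ by \eqref{e.theta}. Hence $y'\in\cO$.

\smallskip\noindent\emph{Step 2: The closure of a boundary point.}
Let $A\in\partial\cO$, and let $(X_i)_{i\le j}$ be an admissible chain whose last term contains a neighbor of $A$. We have $\|X_j\|\le L$. By deleting a term $X_i$ whenever $\|X_{i+1}\setminus X_{i-1}\|\le\delta$, we may assume that $j+1\le j_*$. Set $X_{j+1}:=X_j\cup A$, which adds at most one element.

For a set $X$, let $\iota(X)$ be the largest $i\le j+1$ with $X_i\subset X$. Let $\widehat A$ minimize $S(X)-\mu\,\iota(X)$ over $A\subset X\subset X_{j+1}$. Since $\iota$ is nondecreasing and $\mu j_*=\delta$,
\begin{align}
S(X)&\ge S(\widehat A)-\delta&&\text{if }A\subset X\subset X_{j+1},\label{e.min1}\\
S(X)&\ge S(\widehat A)+\mu\,\mathbf 1_{\{\iota(X)>\iota(\widehat A)\}}&&\text{if }\widehat A\subset X\subset X_{j+1}.\label{e.min2}
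\end{align}
The sets $Z_i:=X_i\cap\widehat A$, for $i\le j+1$, form a chain ending at $\widehat A$.

\smallskip\noindent\emph{Step 3: Uncrossing.}
We claim that $J(Z_i)\le J(X_i)$ for every $i\le j$. This inequality has no error term, which is what allows us to treat paths of arbitrary length.

We may assume $i>\iota(\widehat A)$, since $Z_i=X_i$ otherwise. By Lemma~\ref{l.S}(1) and \eqref{e.min2},
\begin{equation}\label{e.margin}
S(X_i)-S(Z_i)\ge S(X_i\cup\widehat A)-S(\widehat A)-\eta\ge\mu-\eta .
\end{equation}
Let $Y$ attain the minimum defining $\sfd(Z_i)$. By \eqref{e.d} and Lemma~\ref{l.S}(3), $\|Y\|\le L^2$. Set $X^\circ:=Y\cap X_i$, so that $X^\circ\cap\widehat A=Z_i$. Two more applications of Lemma~\ref{l.S}(1), together with \eqref{e.min2}, give
\begin{align*}
\sfd(X_i)-\sfd(Z_i)&\le S(Y\cup X_i)-S(Y)\le S(X_i)-S(X^\circ)+\eta,\\
S(X^\circ)-S(Z_i)&\ge S(X^\circ\cup\widehat A)-S(\widehat A)-\eta\ge-\eta .
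\end{align*}
Hence $\sfd(X_i)-\sfd(Z_i)\le S(X_i)-S(Z_i)+2\eta$. By \eqref{e.margin},
\[
J(X_i)-J(Z_i)\ge\delta\big(S(X_i)-S(Z_i)\big)-2\eta\ge\delta\mu-3\eta\ge0 .
\]

\smallskip\noindent\emph{Step 4: Conclusion.}
Since $A\notin\cO$, the chain $(Z_i)_{i\le j+1}$ is not admissible. By Step~3, this forces $J(\widehat A)>\tau$. From \eqref{e.min1} and the monotonicity of $\sfd$, we obtain
\begin{equation}\label{e.SA}
S(A)\ge\tau-\delta+(1-\delta)\,\sfd(A)\ge\theta+\sfd(A)-5\delta .
\end{equation}
The sets $B_i:=A\cap Z_i$ form a chain ending at $A$. For $i\le j$, Lemma~\ref{l.S}(1), \eqref{e.min1} and the monotonicity of $\sfd$ give
\begin{align*}
S(A)-S(B_i)&\ge S(A\cup Z_i)-S(Z_i)-\eta\\
&\ge S(\widehat A)-S(Z_i)-2\delta\ge J(\widehat A)-J(Z_i)-2\delta\ge-2\delta .
\end{align*}
So Lemma~\ref{l.energy} applies. Using \eqref{e.SA}, $\bar m\le1$ and $\sfd\ge-\eta$, we conclude that
\[
\beta h(A)\le F_*-\sfd(A)+C\eps\qquad\text{for every }A\in\partial\cO .
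\]
The proposition follows from \eqref{e.kraft}.\qed

\section{Random paths and the upper bound}\label{s.upper}

We now connect every configuration to a common random endpoint. Subsection~\ref{s.paths} defines the paths. Subsection~\ref{s.merge} counts the starting points whose paths can merge. Subsection~\ref{s.order} chooses the order in which a configuration is erased. Throughout, $K\ge2$ is a fixed integer.

\subsection{Construction of the paths}\label{s.paths}

A \emph{slot} is a pair $l=(s,i)\in\sS\times\{1,\dots,K\}$. It has species $s(l):=s$ and a capacity $k_l$. The capacities of the slots of species $s$ differ by at most one and add up to $\lambda_sk$. An \emph{order} is an enumeration of the slots, which we use to identify them with $1,\dots,\mathsf n$, where $\mathsf n:=K|\sS|$. The \emph{cyclic order} lists the slots by increasing $i$, with ties broken in a fixed way.

A \emph{filling} of a configuration is a partition into blocks $Z_l\subset V_{s(l)}$ with $|Z_l|=k_l$. The \emph{prefix} of slot $l$ is $X_l:=Z_1\cup\dots\cup Z_{l-1}$. The quantity
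\[
\Phi_j:=\sum_{l>j}\frac{k_l}k\,f_\beta\big(\partial_{s(l)}\xi(R(X_l))\big)
\]
depends only on $j$ and on the order.

Inequality \eqref{e.balanced} is an equality along the segment $\{t\lambda\}$. Differentiating there gives $\partial_s\xi(t\lambda)=\xs'(t)$ for every $s$. Hence, with $B:=Z_1\cup\dots\cup Z_j$,
\begin{equation}\label{e.cyclic}
|\Phi_j-\Phi(\|B\|)|\le C/K\qquad\text{for the cyclic order}.
\end{equation}
If the model is pure and $\beta^2p\le2$, then $\beta^2\partial_s\xi\le2$ on $\prod_s[0,\lambda_s]$. In this case,
\begin{equation}\label{e.any}
\Big|\Phi_j-\Big(1-\|B\|+\frac{\beta^2}2(1-\xi(B))\Big)\Big|\le C/K\qquad\text{for every order}.
\end{equation}

We split each $V_s$ into $K^2$ \emph{pools} of nearly equal sizes. We group the pools into $K$ disjoint \emph{systems}, each of which assigns to every slot its own pool of the same species. For $Y\subset V$ and $a\notin Y$, let $\psi_a(Y):=W(D)$, where $D$ is the set of tuples with exactly one entry equal to $a$ and all other entries in $Y$. For fixed $Y$, these variables are independent, and $k\psi_a(Y)$ has variance $v/\ell$, where $v:=\partial_{s(a)}\xi(R(Y))$.

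Fix a function $u:\R_+\to[0,1-1/K]$. We call $a$ \emph{good for $Y$} if $k\psi_a(Y)\ge u(v)\sqrt{2v}$. This has probability at least $e^{-(u(v)^2+o(1))\ell}$. In a pool disjoint from $Y$, the mean number of good elements is therefore at least $2ke^{(1-u(v)^2-1/(2K))\ell}$, and the ratio of this number to $N$ tends to infinity. We apply Chernoff's inequality and a union bound over all $Y$ with $\|Y\|\le1$. Whp, every such pool then contains at least half that many good elements, and hence at least
\begin{equation}\label{e.choices}
\exp\big((1-u(v)^2-1/K)\,k_l\ell\big)
\end{equation}
subsets of $k_l$ good elements.

Fix a system. To \emph{draw} slot $l$ is to replace $Z_l$ by a uniformly random set of $k_l$ elements of its pool that are good for the current prefix $X_l$. A draw changes the prefixes of all later slots, so these must be drawn again, in a sequence that keeps the errors from accumulating. We define a procedure recursively. For $j>\mathsf n$, $\textsc{Repair}(j)$ does nothing, and otherwise
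\[
\textsc{Repair}(j):\qquad\text{run }\textsc{Repair}(j+1);\quad\text{draw slot }j;\quad\text{run }\textsc{Repair}(j+1).
\]

Let $x\in\Sigma$ be disjoint from the system, and let an order and a filling of $x$ be given. The \emph{path} $(A_t)$ from $x$ is the sequence of configurations produced as follows.
\begin{itemize}
\item For $j=\mathsf n,\dots,1$, draw slot $j$ and run $\textsc{Repair}(j+1)$.
\item Then turn the order into the cyclic order by a shortest sequence of adjacent transpositions, running $\textsc{Repair}(1)$ after each one.
\end{itemize}
The path has at most $T$ steps, where $T$ depends only on $K$ and $|\sS|$. Each step changes one block. The last draws of the slots occur in increasing order, so the law $\varpi$ of the endpoint does not depend on $x$. The \emph{root} at time $t$ is the union of the blocks of $x$ that have not yet been replaced.

\begin{lemma}[Estimates along the paths]\label{l.paths}
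Whp, the following holds for every system, every starting point with its order and filling, and every time $t$. Let $B$ be the root, occupying the first $j$ slots. There are deterministic numbers $v_l$ with $|v_l-\partial_{s(l)}\xi(R(X_l))|\le C/K$ such that
\begin{equation}\label{e.height}
h(A_t)\ge h(B)+\sum_{l>j}\frac{k_l}k\,u(v_l)\sqrt{2v_l}-\frac C{\sqrt K}.
\end{equation}
If $u(v)=\min\{1-1/K,\ \beta\sqrt{v/2}\}$, then, writing $\mathbf P_x$ for the law of the path, for every $A\in\Sigma$,
\begin{equation}\label{e.density}
\mathbf P_x(A_t=A)\le\mathbf 1_{\{B\subset A\}}\exp\Big(N\Big(\beta\big(h(A)-h(B)\big)-\Phi_j+\frac C{\sqrt K}\Big)\Big).
\end{equation}
\end{lemma}

\begin{proof}
For $l>j$, let $Y_l$ be the prefix that slot $l$ had when it was last drawn, and set $v_l:=\partial_{s(l)}\xi(R(Y_l))$. The schedule of the draws is deterministic, and so is $v_l$. Call $\|X_l\triangle Y_l\|$ the \emph{error} of slot $l$.

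\smallskip\noindent\emph{Step 1: The errors never exceed $3/K$.}
We claim that if the slots $l\ge i$ have errors at most $3/K$, then this remains true during $\textsc{Repair}(i)$, and their errors vanish at its end. We argue by downward induction on $i$. The first recursive call makes the errors of the slots $l>i$ vanish. Drawing slot $i$ cancels its own error and raises the later ones to at most $2k_i/k\le3/K$. The second recursive call cancels them again.

Each top-level call to \textsc{Repair} follows a single draw or a single transposition, applied to a state without errors. So the claim applies to all of them.

\smallskip\noindent\emph{Step 2: Energy.}
Consider
\[
\Delta:=h(A_t)-h(B)-\sum_{l>j}\sum_{a\in Z_l}\psi_a(Y_l)=\sum_{l>j}\Big(h(X_l\cup Z_l)-h(X_l)-\sum_{a\in Z_l}\psi_a(Y_l)\Big).
\]
For fixed sets $B$, $(Z_l)$ and $(Y_l)$, this is a centered Gaussian variable. The $l$-th term only involves tuples with one entry in $Z_l$, another entry in $Z_l\cup(X_l\triangle Y_l)$, and all entries in $X_l\cup Y_l\cup Z_l$. These have total mass at most $C/K^2$. Each tuple appears in at most $p_{\max}$ terms, so $\Var\Delta\le C/(KN)$.

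By \eqref{e.count} and Step~1, there are at most $e^{CN}$ choices for all these sets. So whp $|\Delta|\le C/\sqrt K$ for all of them. Since the elements of $Z_l$ are good for $Y_l$, this proves \eqref{e.height}.

\smallskip\noindent\emph{Step 3: Probability.}
The configuration $A$ determines the blocks $(Z_l)_{l>j}$, since these lie in distinct pools. Each was drawn at a deterministic time, uniformly among at least \eqref{e.choices} possibilities given the past. Hence
\[
\mathbf P_x(A_t=A)\le\exp\Big(-N\sum_{l>j}\frac{k_l}k\big(1-u(v_l)^2-1/K\big)\Big).
\]
This probability vanishes unless $A$ contains $B$ and satisfies \eqref{e.height}. For the stated choice of $u$, we have $\beta u(v)\sqrt{2v}+1-u(v)^2\ge f_\beta(v)-C/K$. As $f_\beta$ is Lipschitz, \eqref{e.density} follows.
\end{proof}

\subsection{Counting the extensions of a root}\label{s.merge}

Set $r:=|\sS|\,2^{2K+1}$. For $B\subset x\in\Sigma$, define
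\[
\zeta(x,B):=\max_{B\subset B'\subset x}\big\{\|x\setminus B'\|-c_r(x\,|\,B')\big\}\in[0,1].
\]

\begin{lemma}\label{l.merge}
Whp, every $B\subset V$ satisfies $\sum_{x\in\Sigma,\,x\supset B}e^{-N\zeta(x,B)}\le e^{N/K}$.
\end{lemma}

\begin{proof}
Fix $B$, $\sigma\in[0,1]$ and an integer $m$, and let $\mathcal F:=\{x\supset B:\zeta(x,B)\le\sigma\}$. We expand $|\mathcal F|^m$ as a sum over $x_1,\dots,x_m$. Given $x_1,\dots,x_{i-1}$, let $U:=B\cup x_1\cup\dots\cup x_{i-1}$, and condition on $(g_e)_{e\in\cT(U)}$. This determines whether $x_1,\dots,x_{i-1}$ belong to $\mathcal F$.

There are at most $2^{mk}$ choices for $B':=x_i\cap U$, and then at most $e^{N(1-\|B'\|)+Ck}$ choices for $x_i$. The variable $c_r(x_i\,|\,B')$ is independent of the conditioning. If $x_i\in\mathcal F$, this variable is at least $1-\|B'\|-\sigma$, an event of probability at most $e^{-N(1-\|B'\|-\sigma)+o(N)}$. By induction on $i$, we get $\E|\mathcal F|^m\le e^{mN\sigma+o(N)}$.

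By Markov's inequality and a union bound over the $e^{N+o(N)}$ sets $B$ with $\|B\|\le1$, whp $|\mathcal F|\le e^{N(\sigma+2/m)}$ for every $B$. We take $m=6K$ and let $\sigma$ range over the multiples of $1/(3K)$.
\end{proof}

\subsection{The order of erasure}\label{s.order}

\begin{lemma}\label{l.order}
Assume that the model is pure. Whp, every $x\in\Sigma$ has an order and a filling such that, for every $j$, the set $B:=Z_1\cup\dots\cup Z_j$ satisfies
\[
\beta\big(h(x)-h(B)\big)+\zeta(x,B)\le\sfb(\beta)+\Phi_j+C/\sqrt K .
\]
If $\beta^2p>2$, the order is the cyclic one.
\end{lemma}

\begin{proof}
In this proof, $\lesssim$ denotes an inequality up to an additive error $C/\sqrt K$. We work on the events of Lemmas~\ref{l.first} and~\ref{l.continuity}, with errors of order $1/K$.

\smallskip\noindent\emph{Step 1: Regularization.}
We use the energy increment argument of \cite{FK}. Start from the partition $\cP$ of $x$ into species. Refine it by a set $B\subset x$ whenever this increases $c(\cP)$ by more than $1/K$. Since $c_r(x)\le2$, this stops after at most $2K$ refinements.

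Let $G$ be the function equal to $W(D)/\nu(D)$ on each cell $D$ of the final partition $\cP$. For $B\subset x$, set
\[
\hat h(B):=\int_{\cT(B)}G\d\nu,\qquad\hat c(B):=\frac12\int_{\cT(B)}G^2\d\nu,\qquad\hat S(B):=\|B\|-\hat c(B).
\]
The analogue of $G$ for the partition refined by $B$ is within $\sqrt{2/K}$ of $G$ in $L^2(\nu)$. Therefore, for every $B\subset x$,
\[
|h(B)-\hat h(B)|\lesssim0,\qquad\hat c(B)\lesssim c_r(B)\lesssim\|B\|,\qquad\hat c(x)-\hat c(B)\lesssim c_r(x\,|\,B).
\]
So the left side in the lemma is bounded, up to $C/\sqrt K$, by
\[
\Lambda(B):=\beta\big(\hat h(x)-\hat h(B)\big)+\max_{B\subset B'\subset x}\big(\hat S(x)-\hat S(B')\big).
\]

Each of $\hat h(B)$, $\hat c(B)$ and $\xi(B)$ is a homogeneous polynomial of degree $p$ in the fractions $(|B\cap P|/|P|)_{P\in\cP}$. The last two have nonnegative coefficients. We thus regard $\hat S$ as a function on $[0,1]^{\cP}$. By rounding the fractions upward, we have $0\lesssim\hat S$ on all of $[0,1]^{\cP}$.

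For $Y\subset x$, give the $i$-th element of $P\cap Y$ the key $(i-1)/|P\cap Y|$. We call an enumeration of $Y$ by increasing keys \emph{proportional}. An initial segment whose last key is $t$ contains between $t|P\cap Y|$ and $t|P\cap Y|+1$ elements of each $P$.

In Steps~2 and~3, we find an enumeration of $x$ whose initial segments $B$ all satisfy
\begin{equation}\label{e.goal}
\Lambda(B)\lesssim\sfb(\beta)+\Psi(B),\qquad\Psi(B):=\begin{cases}\Phi(\|B\|)&\text{if }\beta^2p>2,\\ 1-\|B\|+\frac{\beta^2}2(1-\xi(B))&\text{if }\beta^2p\le2.\end{cases}
\end{equation}

\smallskip\noindent\emph{Step 2: The case $\beta^2p>2$.}
We take a proportional enumeration of $x$. Let $B$ be an initial segment with last key $t$. Then $\|B\|=t+o(1)$, and $\hat h(B)=t^p\hat h(x)+o(1)$ by the Cauchy--Schwarz inequality.

The fractions of any $B'\supset B$ can be written as $t\mathbf 1+(1-t)z$ with $z\in[0,1]^{\cP}$. Since $\hat c$ is convex on the segment from $z$ to $\mathbf 1$, we get $t\hat S(x)\lesssim\hat S(B')$. Also $\hat h(x)\le\sqrt{2\hat c(x)}$ and $\hat c(x)\lesssim1$. With $\varrho(t):=1+t+\dots+t^{p-1}$, formula \eqref{e.f} therefore gives
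\[
\Lambda(B)\lesssim\beta(1-t^p)\sqrt{2\hat c(x)}+(1-t)(1-\hat c(x))\lesssim(1-t)f_\beta(\varrho(t)^2).
\]

It remains to check that $\Gamma(t):=(1-t)f_\beta(\varrho(t)^2)-\Phi(t)\le\sfb(\beta)$. If $\beta\varrho(t)\ge\sqrt2$, then $\Gamma(t)=\beta\sqrt2(1-t^p)-\Phi(t)$, and this is clear.

Otherwise $\beta<\sqrt2$. By the arithmetic-geometric mean inequality, $\varrho(q_*)\ge p\,q_*^{(p-1)/2}=\sqrt p$. So there is $t_1\in(t,q_*]$ with $\beta\varrho(t_1)=\sqrt2$. On $[0,t_1]$, we have $\beta^2\xs'\le2$, and hence $\Gamma(t')=\frac{\beta^2}2\varrho(t')(t'-t'^p)+\text{const}$. This function increases on $[0,t_1]$, so $\Gamma(t)\le\Gamma(t_1)\le\sfb(\beta)$.

\smallskip\noindent\emph{Step 3: The case $\beta^2p\le2$.}
Set $\alpha:=\beta/\sqrt2<1$ and $\kappa:=2\alpha-\alpha^2$. In this case $\sfb(\beta)=\max_q\{\kappa(1-q^p)-(1-q)\}$. Define
\[
c'(B):=\alpha\,\hat c(B)+\alpha(1-\alpha)\,\xi(B),\qquad S'(B):=\|B\|-c'(B).
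\]
The function $S'$ is submodular. Let $B\subset B'\subset x$. We use the elementary inequalities
\begin{align*}
\beta G-\tfrac12G^2&\le\tfrac12\beta^2&&\text{on }\cT(x)\setminus\cT(B'),\\
\beta G&\le\tfrac12\beta^2+\tfrac\alpha2G^2+\alpha(1-\alpha)&&\text{on }\cT(B')\setminus\cT(B).
\end{align*}
Integrating them gives
\begin{equation}\label{e.hidden}
\Lambda(B)\le\Psi(B)+\max_{B\subset B'\subset x}\big(S'(B)-S'(B')\big).
\end{equation}

Every $Y\subset x$ satisfies $c'(Y)\lesssim\kappa\|Y\|$. So an initial segment $B$, with last key $t$, of a proportional enumeration of $Y$ satisfies
\begin{equation}\label{e.thin}
S'(B)-S'(Y)\le(1-t^p)\,c'(Y)-(1-t)\|Y\|+o(1)\le\sfb',
\end{equation}
where $\sfb':=\sfb(\beta)+C/\sqrt K$.

Now choose an enumeration of $x$, with initial segments $B_0,\dots,B_k$, for which the decreasing rearrangement of $(S'(B_i))_{i\le k}$ is lexicographically minimal. We claim that $S'(B_j)-S'(B')\le\sfb'$ whenever $B_j\subset B'\subset x$.

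Suppose this fails for some $j$, and let $Y$ minimize $S'$ among the sets between $B_j$ and $x$. Enumerate $Y$ proportionally, and then list the other elements of $x$ in their old order. By \eqref{e.thin}, the new initial segments inside $Y$ have values strictly below $S'(B_j)$. The later ones are the sets $Y\cup B_i$, for distinct indices $i>j$. Since $B_j\subset Y\cap B_i$, they satisfy
\[
S'(Y\cup B_i)\le S'(B_i)+S'(Y)-S'(Y\cap B_i)\le S'(B_i).
\]
So for every $\sigma\ge S'(B_j)$, the number of values that are at least $\sigma$ has not increased, and for $\sigma=S'(B_j)$ it has decreased. This contradicts minimality. The claim and \eqref{e.hidden} give \eqref{e.goal}.

\smallskip\noindent\emph{Step 4: From enumerations to fillings.}
Fill the slots of each species one after another, following the enumeration. Use the cyclic order if $\beta^2p>2$, and otherwise order the slots by the positions of their last elements. In both cases, each set $B=Z_1\cup\dots\cup Z_j$ lies in an initial segment $B^+$ with $\|B^+\setminus B\|\le C/K$.

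We have $\hat S(B'\cup B^+)\le\hat S(B')+C/K$ for every $B'\supset B$. Together with Lemma~\ref{l.continuity}, this gives $\Lambda(B)\lesssim\Lambda(B^+)$. The lemma follows from \eqref{e.goal}, \eqref{e.cyclic} and \eqref{e.any}.
\end{proof}

\section{Proof of the main results}\label{s.conclusion}

We combine the separating set of Section~\ref{s.lower} with the paths of Section~\ref{s.upper}. One observation is used in both proofs. Given $x,x'\in\Sigma$, one of the $K$ systems meets $x\cup x'$ in at most $2k/K$ elements. By replacing these elements, we obtain configurations $\tilde x,\tilde x'$ that are disjoint from this system and satisfy
\begin{equation}\label{e.tilde}
\|x\setminus\tilde x\|\le2/K,\qquad\|x'\setminus\tilde x'\|\le2/K .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t.barrier}]
\emph{Step 1: Relaxation time.}
Let $y,y'\in\Sigma_{\eta_0}$ be disjoint, as provided by Lemma~\ref{l.ground}, and let $\cO$ be given by Proposition~\ref{p.cut}. We have $\cE(\mathbf 1_\cO)\le\pi(\partial\cO)$ and $\Var_\pi\mathbf 1_\cO\ge\frac12\min\{\pi(y),\pi(y')\}$. Hence whp
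\[
\trel\ge\tfrac12\,e^{N(\beta\sqrt2-\beta\eta_0-F_*-C\eps)}\ge e^{N(\sfb(\beta)-C\eps)} .
\]
As $\eps$ is arbitrary, this proves the last assertion.

\smallskip\noindent\emph{Step 2: Upper bound on $\mathsf L$.}
Take $\beta=\sqrt2$. On $[q_*,1]$, we have $F'=\sqrt2\big(\sqrt2\,\xs'-\sqrt{2\xs'}\big)\ge0$, so $F_*=F(q_*)=\sqrt2\,\Econn$. Every path from $y'$ to $y$ meets $\partial\cO$, and Proposition~\ref{p.cut} gives $h\le\Econn+C\eps$ there.

\smallskip\noindent\emph{Step 3: Lower bound on $\mathsf L$.}
Let $y,y'\in\Sigma_\eta$, and choose a system and $\tilde y,\tilde y'$ as in \eqref{e.tilde}. Run the paths from $\tilde y$ and $\tilde y'$ with $u\equiv1-1/K$, the cyclic order and arbitrary fillings. Their endpoints have the same law, so we can choose realizations with the same endpoint.

Let $B$ be a root of either path, and let $q:=\|B\|$. By Lemmas~\ref{l.continuity} and~\ref{l.ground}(2), $h(B)\ge\sqrt2\,\xs(q)-C(\sqrt\eta+K^{-1/2})$. Then \eqref{e.height} gives
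\[
h(A_t)\ge\sqrt2\,\xs(q)+\int_q^1\sqrt{2\xs'}-C\big(\sqrt\eta+K^{-1/2}\big)\ge\Econn-C\big(\sqrt\eta+K^{-1/2}\big).
\]
We realize each change of block, as well as the passages from $y$ to $\tilde y$ and from $y'$ to $\tilde y'$, by single replacements. By Lemma~\ref{l.continuity}, this lowers the level by at most $C/\sqrt K$. It remains to take $K$ large and $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
The lower bound is part of Theorem~\ref{t.barrier}, so we prove the upper bound. We work on the events of Lemmas~\ref{l.continuity}, \ref{l.paths}, \ref{l.merge} and~\ref{l.order}. Call $A,A'\in\Sigma$ \emph{close} if $\|A\setminus A'\|\le2/K$, and set
\[
\cE_K(\varphi):=\sum_{A,A'\text{ close}}\pi(A)\big(\varphi(A)-\varphi(A')\big)^2 .
\]
Join each close pair by a shortest path. By Lemma~\ref{l.continuity}, the values of $\pi$ along this path are comparable up to a factor $e^{CN/\sqrt K}$. By \eqref{e.count}, each edge is used by at most $e^{CN/K}$ pairs. Since $\log(kn)=o(N)$, we obtain
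\begin{equation}\label{e.compare}
\cE_K\le e^{CN/\sqrt K}\,\cE .
\end{equation}

Fix a system, and let $\Sigma'$ be the set of configurations disjoint from it. For $x\in\Sigma'$, run the path with the function $u$ of \eqref{e.density} and with the order and filling of Lemma~\ref{l.order}. Transpositions occur only when $\beta^2p\le2$ and the root is empty. By \eqref{e.any}, they change $\Phi_0$ by at most $C/K$ in total. Hence \eqref{e.density} and Lemma~\ref{l.order} give, at every time $t$, with root $B$,
\[
\pi(x)\,\mathbf P_x(A_t=A)\le\pi(A)\,\mathbf 1_{\{B\subset A\}}\,e^{N(\sfb(\beta)-\zeta(x,B)+C/\sqrt K)} .
\]
A configuration has $2^k=e^{o(N)}$ subsets. So Lemma~\ref{l.merge} yields
\[
\sum_{x\in\Sigma'}\pi(x)\sum_t\mathbf P_x(A_t=A)\le\pi(A)\,e^{N(\sfb(\beta)+C/\sqrt K)} .
\]
The paths have at most $T$ steps, each between close configurations, and their endpoints have law $\varpi$. By the Cauchy--Schwarz inequality,
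\begin{equation}\label{e.hub}
\sum_{x\in\Sigma'}\pi(x)\big(\varphi(x)-\varpi(\varphi)\big)^2\le e^{N(\sfb(\beta)+C/\sqrt K)}\,\cE_K(\varphi).
\end{equation}

Finally, we write $\Var_\pi\varphi=\frac12\sum_{x,x'}\pi(x)\pi(x')(\varphi(x)-\varphi(x'))^2$. For each pair, we choose a system and $\tilde x,\tilde x'$ as in \eqref{e.tilde}, and we decompose the difference along
\[
\varphi(x),\quad\varphi(\tilde x),\quad\varpi(\varphi),\quad\varphi(\tilde x'),\quad\varphi(x').
\]
The first and last differences are controlled by $\cE_K(\varphi)$. For the two others, note that $\pi(x)\le e^{CN/\sqrt K}\pi(\tilde x)$, and that each $\tilde x$ is close to at most $e^{CN/K}$ configurations. We can thus apply \eqref{e.hub} to each of the $K$ systems. Together with \eqref{e.compare}, this shows that whp
\[
\Var_\pi\varphi\le e^{N(\sfb(\beta)+C/\sqrt K)}\,\cE(\varphi)\qquad\text{for every }\varphi .
\]
Since $K$ is arbitrary, the proof is complete.
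\end{proof}

\end{document}
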